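\documentclass[twoside]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage[left=3.5cm,top=3.5cm,right=3.5cm,bottom=2.5cm]{geometry}

\newcommand{\Isom}{\mathit{Isom}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}

\begin{document}

\title{\textbf{The joint stable length in coarsely convex spaces of finite rank}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a symmetric set of isometries of a coarsely convex metric space of finite asymptotic rank moves some point by at most a fixed multiple of its joint stable length, plus a constant. The multiple depends only on the rank. The space need not be proper, geodesic or strictly convex, and the isometries need not respect its convex structure. The inequality comes from a Lipschitz center which every such space carries. We deduce that infinite finitely generated subgroups of cocompact discrete groups escape at a uniform linear speed, that torsion subgroups are finite when the space is uniformly convex at large scale, and an equivariant Lipschitz extension theorem. We also show that the Berger-Wang identity fails in a CAT(0) group.
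\end{abstract}

{\small
\paragraph{Mathematics Subject Classification (2020).} 53C23, 20F65, 51F30.
\vspace{-2ex}
\paragraph{Keywords.} Joint stable length, conical bicombing, asymptotic rank, torsion subgroup.
}

\section{Introduction}

Let $X$ be a non empty metric space, with distance written $|x-y|$, and let $\delta\geq0$. We call $X$ \emph{$\delta$-convex} if one can choose maps $\sigma_{xy}:[0,1]\to X$, for $x,y\in X$, so that $\sigma_{xy}(0)=x$, $\sigma_{xy}(1)=y$, $\sigma_{xx}$ is constant, and
\begin{equation}\label{conv}
|\sigma_{xy}(t)-\sigma_{x'y'}(t')|\leq(1-t)|x-x'|+t|y-y'|+|t-t'|\,|x'-y'|+\delta. \tag{conv.}
\end{equation}
This is weaker than the notion of the same name in \cite[Chpt. 10]{cdp}, where all geodesics are constrained. For $\delta=0$ it says that $X$ has a \emph{conical bicombing} \cite{dl}. This is the case for CAT(0) spaces, Busemann spaces, normed spaces and injective spaces. Allowing $\delta>0$ adds the geodesic Gromov hyperbolic spaces, and makes the class stable under bounded changes of the metric. No compatibility between $\sigma$ and the isometry group $\Isom(X)$ is required.

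The \emph{(asymptotic) rank} of $X$ is the supremum of the integers $k$ such that some asymptotic cone of $X$, taken with any sequence of base points, contains a bi-Lipschitz copy of a compact subset of $\R^k$ of positive measure \cite{wen}. Geodesic hyperbolic spaces have rank at most one. For a proper cocompact $0$-convex space the rank is the largest dimension of an isometrically embedded normed space \cite{kle,des}, so it is finite. By the \emph{dimension} of $X$ we mean the supremum of the covering dimensions of its compact subsets. Given $n\geq1$, we will work under one of two hypotheses:
\begin{itemize}
\item[$(\mathrm{R}_n)$] $X$ is $\delta$-convex for some $\delta$, and has rank at most $n$.
\item[$(\mathrm{D}_n)$] $X$ is complete, $0$-convex, and has dimension at most $n$.
\end{itemize}

We use the notation of Oreg\'on-Reyes \cite{or}. For a non empty set $\Sigma\subset\Isom(X)$ put $|\Sigma|_x=\sup_{g\in\Sigma}|gx-x|$. The set is \emph{bounded} if this number is finite, and \emph{symmetric} if $\Sigma=\Sigma^{-1}$. With $\Sigma^k$ the set of products of $k$ elements, the \emph{joint stable length} and the \emph{minimal length} of a bounded set are
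\[
\D(\Sigma)=\lim_{k\to\infty}\frac{|\Sigma^k|_x}{k},\qquad d(\Sigma)=\inf_{x\in X}|\Sigma|_x .
\]
We also write $d^\infty(\Sigma)=\sup_{g\in\Sigma}\D(\{g\})$. In any metric space, $d^\infty(\Sigma^k)/k\leq\D(\Sigma)\leq d(\Sigma)$.

For matrices, Rota and Strang \cite{rs} showed that the joint spectral radius is the infimum, over all operator norms, of the largest norm in the set. The geometric counterpart is a bound for $d(\Sigma)$ in terms of $\D(\Sigma)$. In \cite[Sec. 6.1]{or} it is asked whether $d(\Sigma)\leq\D(\Sigma)+C$ in geodesic hyperbolic spaces, and it is suggested that $\delta$-convexity should be enough. Breuillard and Fujiwara proved this inequality for hyperbolic spaces, and a version with a multiplicative constant for symmetric spaces of non-compact type \cite[Thm. 1.4 \& Prop. 1.6]{bf}. For general CAT(0) spaces they obtained $d(\Sigma^k)\geq\sqrt{k}\,d(\Sigma)/2$, which gives no information on $\D(\Sigma)$. See \cite{bn} for cocycles over a single transformation or an abelian group, and \cite{ize,ft} for the drift of random walks.

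Our main result says that for symmetric sets, convexity and finite rank are enough:

\begin{teo}\label{main}
For every $n\geq1$ there is a constant $A=A(n)$ with the following property. If $X$ satisfies $(\mathrm{R}_n)$, there is $B=B(X)$ such that every bounded symmetric set $\Sigma\subset\Isom(X)$ satisfies
\begin{equation}\label{mainineq}
d(\Sigma)\leq A\,\D(\Sigma)+B.
\end{equation}
If $X$ satisfies $(\mathrm{D}_n)$, then \eqref{mainineq} holds with $B=0$.
\end{teo}

In particular \eqref{mainineq} holds in every proper cocompact CAT(0) or Busemann space. One cannot take $A=1$, even in the Euclidean plane, and no constants work in Hilbert space (see Section \ref{euclid}). We do not know whether symmetry is necessary. For a general bounded set we only obtain $d(\Sigma)\leq A\,\D(\Sigma\cup\Sigma^{-1})+B$.

The point with small displacement is found as the center of a weighted orbit. The circumcenter is of no use here: it need not exist or be unique, and already in the plane it is only H\"older continuous. Fix $o\in X$ and let $\F$ be the set of functions $f:X\to\R$ such that $f(x)-|x-o|$ is bounded below. Write $\|f-f'\|=\sup_X|f-f'|\in[0,\infty]$.

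\begin{teo}\label{center}
If $X$ satisfies $(\mathrm{R}_n)$, there are a constant $B$ and a map $c:\F\to X$ such that $c(|\cdot-x|)=x$ for all $x\in X$, and
\begin{equation}\label{centerineq}
|g\,c(f)-c(f')|\leq A(n)\,\|f\circ g^{-1}-f'\|+B
\end{equation}
for all $f,f'\in\F$ and $g\in\Isom(X)$. If $X$ satisfies $(\mathrm{D}_n)$, the same holds with $B=0$.
\end{teo}

In $\R^n$ this role is played by the Steiner point, and in injective spaces by the retractions of \cite[Sec. 3]{lang}. Our construction uses the transform from the theory of injective hulls, and it is a quantitative form of the classical idea of iterating Chebyshev centers, which goes back to Brodskii and Milman \cite{bm}.

These theorems have the following applications.

\paragraph{Failure of the Berger-Wang identity.}
In hyperbolic spaces and in symmetric spaces of non-compact type one has $\D(\Sigma)=\limsup_k d^\infty(\Sigma^k)/k$ \cite{or,bf}, in analogy with the theorem of Berger and Wang \cite{bw}. This identity fails for certain non-discrete groups of Euclidean isometries \cite{bf}. Combining that phenomenon with the construction of Leary and Minasyan \cite{lm}, we show that discreteness and cocompactness do not restore it. So $\D(\Sigma)$ cannot be replaced in \eqref{mainineq} by stable lengths of individual products.

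\begin{prop}\label{bwfails}
There are a group $G$ acting properly and cocompactly on a proper CAT(0) space, and finite symmetric sets $\Sigma_m\subset G$, such that $\D(\Sigma_m)\to\infty$ while $d^\infty(\Sigma_m^k)\leq k$ for all $m$ and $k$.
\end{prop}

\paragraph{Subgroups of discrete groups.}
An isometric action of a group $G$ on $X$ is \emph{uniformly proper} if $\sup_x\#\{g\in G:|gx-x|\leq r\}<\infty$ for each $r$. Proper cocompact actions on proper spaces are examples. For these actions the additive constant disappears. The case of symmetric spaces is treated in \cite[Cor. 1.9]{bf}.

\begin{coro}\label{speed}
Let $G$ act uniformly properly on a $\delta$-convex space of finite rank. Then the finite subgroups of $G$ have bounded order, and there is $\kappa>0$ such that
\[
\D(\Sigma)\geq\kappa\,(1+d(\Sigma))
\]
for every finite symmetric set $\Sigma\subset G$ generating an infinite subgroup.
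\end{coro}

In a hyperbolic space, $\D(\Sigma)>0$ forces some product to be a hyperbolic isometry \cite{or}. We have a substitute for this in higher rank. Call a $\delta$-convex space \emph{uniformly convex at large scale} if for each $\epsilon>0$ there is $\alpha\in(0,1)$ such that, for all large enough $r$,
\[
|x-y|\leq r,\quad|x-y'|\leq r,\quad|y-y'|\geq\epsilon r\quad\Longrightarrow\quad|x-\sigma_{yy'}(1/2)|\leq(1-\alpha)r.
\]
This holds for CAT(0) spaces, geodesic hyperbolic spaces, uniformly convex Busemann spaces, and all $\delta$-convex spaces whose asymptotic cones are CAT(0).

\begin{teo}\label{torsion}
Let $G$ act uniformly properly on a $\delta$-convex space of finite rank which is uniformly convex at large scale. Then every torsion subgroup of $G$ is finite.
\end{teo}

For CAT(0) groups this is a recent theorem of Hou, Izeki, Ji, Karlsson and Wu \cite{hijkw}, which settled a long-standing problem. The plan of playing bounded exponent against positive drift is theirs. Here the drift is supplied by Theorem \ref{main}, and neither harmonic maps nor angles are used.

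\paragraph{Lipschitz maps.}
Lipschitz extension theorems are known for several classes of Hadamard spaces \cite{lps}, and for complete Lipschitz connected targets of finite Nagata dimension \cite{ls}. Theorem \ref{center} gives an equivariant one, under a purely topological bound on the dimension.

\begin{coro}\label{lipschitz}
Suppose that $X$ satisfies $(\mathrm{D}_n)$. Let a group $\Gamma$ act by isometries on $X$ and on a metric space $M$, and let $Z\subset M$ be non empty and invariant. If $F:Z\to X$ is equivariant and $|F(p)-F(q)|\leq\lambda|p-q|+C$ on $Z$, with $\lambda,C\geq0$, then there is an equivariant $A\lambda$-Lipschitz map $\tilde F:M\to X$ with $|\tilde F(p)-F(p)|\leq AC$ for all $p\in Z$.
\end{coro}

For $C=0$ and trivial $\Gamma$, this says that $X$ is an absolute Lipschitz retract. For $\lambda=0$, it says that a group of isometries with bounded orbits fixes a point, which is false for Busemann spaces of infinite dimension \cite{bas}.

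\paragraph{Organization of the paper.}
Section \ref{euclid} contains the Euclidean examples and the proof of Proposition \ref{bwfails}. Theorems \ref{main} and \ref{center} are proved in Section \ref{proofs}, which does not depend on Section \ref{euclid}. Subgroups are studied in Section \ref{subgroups} and Lipschitz maps in Section \ref{maps}. Some questions are collected in Section \ref{questions}. Appendix \ref{appendix} records the facts from dimension theory that we need.

\section{The case of Euclidean spaces}\label{euclid}

\subsection{The multiplicative constant}

Let $\Sigma$ consist of the reflections of the plane in the sides of an equilateral triangle of inradius $\rho$. The signed distances from a point to the three sides add up to $3\rho$, so $d(\Sigma)=2\rho$. A product of two distinct reflections is a rotation by $2\pi/3$ about a vertex, and it moves the center by $2\sqrt3\rho$. Hence $\D(\Sigma)\leq\sqrt3\rho$. Letting $\rho\to\infty$ we get $A(2)\geq2/\sqrt3$. So the purely additive inequality proposed in \cite[Sec. 6.1]{or} does not extend to $\delta$-convex spaces.

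The hypothesis on the rank cannot be dropped either. By \cite{ctv}, there is a finite symmetric set of isometries of Hilbert space with $\D(\Sigma)=0<d(\Sigma)$ (see also \cite{bf}). Conjugating by dilations makes $d(\Sigma)$ as large as we wish.

\subsection{The Berger-Wang identity in CAT(0) groups}

\begin{proof}[Proof of Proposition \ref{bwfails}]
Identify $\R^4$ with the quaternions. Let $\Lambda=\Z+\Z i+\Z j+\Z ij$, $q_1=(3+4i)/5$ and $q_2=(3+4j)/5$. Consider the multiple HNN extension
\[
G=\left\langle\Lambda,t_1,t_2\;\middle|\;t_1vt_1^{-1}=q_1v,\ \ t_2vt_2^{-1}=q_2v\ \text{ for }v\in5\Lambda\right\rangle .
\]
It acts on $\R^4$, with $\Lambda$ acting by translations and $t_1,t_2$ by left multiplication by $q_1,q_2$. It also acts on its Bass-Serre tree $T$, which is locally finite and has one orbit of vertices. The stabilizer of the base vertex is $\Lambda$, which acts properly and cocompactly on $\R^4$. So $G$ acts properly and cocompactly on the CAT(0) space $X=\R^4\times T$, which satisfies $(\mathrm{D}_5)$.

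We recall why a reduced word $q$ of length $l\geq1$ in $q_1^{\pm1},q_2^{\pm1}$ is different from $1$. The quaternion $5^lq$ is a product of factors $3\pm4i$, $3\pm4j$, and no two consecutive factors are conjugate quaternions. In $\Lambda/5\Lambda\cong M_2(\mathbb{F}_5)$ each factor has rank one, being non-zero and of norm $25$. The product of two consecutive factors has real part $-7$ or $9$, so it is non-zero modulo $5$. A product of rank one matrices vanishes only if the product of two consecutive ones does. Thus $5^lq\notin5\Lambda$ and $q\neq1$.

Let $a\in\Lambda$ be the translation by $1$, and let $\Sigma_m=\{(a^mt_1)^{\pm1},t_2^{\pm1}\}$. A non empty reduced word in these generators acts on $\R^4$ as $x\mapsto qx+v$ with $q\neq1$, so it fixes a point of $\R^4$. Each generator moves the base vertex of $T$ by $1$. Therefore $d^\infty(\Sigma_m^k)\leq k$. On the other hand $|q_1-1|=|q_2-1|$, so
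\[
d(\Sigma_m)\geq\inf_{x\in\R^4}\max\big(|(q_1-1)x+m|,\,|(q_2-1)x|\big)\geq m/2 .
\]
By Theorem \ref{main}, $\D(\Sigma_m)\geq m/(2A(5))$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{center}}\label{proofs}

We will modify a function $f\in\F$ in $n$ steps, each of them Lipschitz in $f$, until it grows linearly away from its minimum. The minimum point of such a function moves in a Lipschitz way. Each step adds a small multiple of the farthest-distance function of the region where the previous function is almost minimal. If the last function is still not sharp, every step contributes one side of a large cube in $X$, and this contradicts the bound on the rank.

\subsection{Sharpening a function}

For $f\in\F$ define
\[
f^*(x)=\sup_{a\in X}\big(|x-a|-f(a)\big),\qquad r(f)=\inf f+\inf f^* .
\]
The function $f^*$ is finite, $1$-Lipschitz and belongs to $\F$. Also $0\leq r(f)<\infty$ and $\|f^*-h^*\|\leq\|f-h\|$. We call $a$ an \emph{$\epsilon$-minimizer} of $f$ if $f(a)\leq\inf f+\epsilon$. The number $r(f)$ measures how well such points are determined:

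\begin{lema}\label{radius}
Let $f,h\in\F$ and $\epsilon\geq0$, and let $a$ and $a'$ be $\epsilon$-minimizers of $f$ and $h$ respectively. Then:
\begin{itemize}
\item[i)] $f^*(x)-f^*(a)\geq|x-a|-2r(f)-2\epsilon$ for all $x\in X$.
\item[ii)] $|a-a'|\leq\|f-h\|+r(f)+r(h)+2\epsilon$.
\end{itemize}
\end{lema}

\begin{proof}
For every $z$ we have $f^*(a)\leq f^*(z)+|z-a|\leq2f^*(z)+f(a)$. Hence $f^*(a)+f(a)\leq2r(f)+2\epsilon$. Together with $f^*(x)\geq|x-a|-f(a)$ this gives i). Now add inequality i) for $f$ at $x=a'$ and inequality i) for $h$ at $x=a$. The left hand side of the sum is at most $2\|f^*-h^*\|$, and ii) follows.
\end{proof}

Fix $n\geq1$ and the constants
\[
\ell_j=100^{\,j-n-1}\quad(0\leq j\leq n),\qquad N=(1+1/\ell_0)^n,\qquad\eta=\frac{\ell_0}{200N}.
\]
Given $f\in\F$, put $f_0=f$ and $\psi_{-1}=0$, and define recursively
\begin{equation}\label{recursion}
\psi_j=\psi_{j-1}+\eta^jf_j^*,\qquad f_{j+1}=\eta^{-j-2}\psi_j\qquad(j\geq0).
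\end{equation}
All the functions $f_j$ belong to $\F$, and they are continuous for $j\geq1$. The construction commutes with isometries. If $f=|\cdot-x|$, then every $f_j$ is a positive multiple of $f$. Since $\sum_i\eta^i\leq2\leq\eta^{-1}$, an induction gives $\|f_j-h_j\|\leq\eta^{-j(j+5)/2}\|f-h\|$. In particular
\begin{equation}\label{defA}
\|f_n-h_n\|\leq A\,\|f-h\|,\qquad\text{where }A=A(n):=\eta^{-n(n+5)/2}.
\end{equation}

\begin{lema}\label{doubling}
For all $j\geq0$ we have $r(f_{j+1})\leq2r(f_j)$.
\end{lema}

\begin{proof}
Let $\epsilon>0$ and let $a$ be an $\epsilon$-minimizer of $f_j$. Then $\psi_{j-1}(x)-\psi_{j-1}(a)\geq-\eta^j\epsilon$ for all $x$. By Lemma \ref{radius} i),
\[
|x-a|-2r(f_j)-3\epsilon\leq\eta^{-j}\big(\psi_j(x)-\psi_j(a)\big)\leq f_{j+1}(x)-\inf f_{j+1}.
\]
Taking the supremum over $x$ we get $f_{j+1}^*(a)+\inf f_{j+1}\leq2r(f_j)+3\epsilon$.
\end{proof}

\subsection{Construction of a cube}

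Convexity is used only in the next statement.

\begin{prop}\label{cube}
Let $X$ be $\delta$-convex, $f\in\F$ and $\rho>0$. Suppose that $N\delta\leq\eta^{n+1}\rho$ and $r(f_n)\geq12\cdot2^n\rho$. Then there is a map $Q:[0,1]^{n+1}\to X$ such that
\[
|Q(s)-Q(s')|\leq\rho\,\|s-s'\|_\infty+(n+1)\delta,
\]
and such that the images of any two opposite faces are at distance at least $\ell_0\rho/4$.
\end{prop}

\begin{proof}
Dividing the metric and $f$ by $\rho$, we may assume $\rho=1$. Put $e=\eta^{n+1}$, so that $N\delta\leq e$. By Lemma \ref{doubling}, $r(f_j)\geq12$ for $0\leq j\leq n$. Taking $x'=y'=a$ in \eqref{conv} gives
\begin{equation}\label{distconv}
|\sigma_{xy}(t)-a|\leq(1-t)|x-a|+t|y-a|+\delta .
\end{equation}
So each $f_j^*$ satisfies the convexity inequality along $\sigma$ with error $\delta$, and each $\psi_j$ satisfies it with error $2\delta$.

From now on $y$ denotes an $e$-minimizer of $\psi_n$. Since $\psi_n-\psi_j$ is $2\eta^{j+1}$-Lipschitz,
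\begin{equation}\label{lower}
\psi_j(z)\geq\psi_j(y)-3\eta^{j+1}\qquad\text{if }|z-y|\leq1\text{ and }0\leq j\leq n.
\end{equation}

Let $Q_{n+1}$ be the point $y$, seen as a cube of dimension zero. For $j=n,n-1,\dots,0$ we will choose a point $b_j$ with $|y-b_j|\geq10$, and set
\[
Q_j(s_j,\dots,s_n)=\sigma_{zb_j}(s_j\tau_j),\qquad\text{where }z=Q_{j+1}(s_{j+1},\dots,s_n),\quad\tau_j=\frac{\ell_j}{|y-b_j|}.
\]
We also write $Q_j$ for the image of this map. If $|z-y|\leq1$, then
\begin{equation}\label{step}
0.9\,\ell_j\leq\tau_j|z-b_j|\leq1.1\,\ell_j,\qquad|\sigma_{zb_j}(s_j\tau_j)-z|\leq2\ell_j .
\end{equation}
As $\sum_j\ell_j\leq1/99$, induction and \eqref{conv} show that, for any such choice of the points $b_j$,
\begin{equation}\label{size}
|Q_j(s)-y|\leq\frac1{49},\qquad|Q_j(s)-Q_j(s')|\leq\frac{\|s-s'\|_\infty}{50}+(n+1)\delta .
\end{equation}
Consider the non-negative $2$-Lipschitz functions
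\[
u_j(z)=f_j^*(z)-|z-b_j|+f_j(b_j).
\]
We claim that the points $b_j$ can be chosen so that for $0\leq j\leq n$:
\begin{itemize}
\item[$(a_j)$] $\psi_j\leq\psi_j(y)+3\eta^{j+1}$ on $Q_{j+1}$.
\item[$(b_j)$] $u_j\leq\ell_j/10$ on $Q_{j+1}$, which is the face $s_j=0$ of $Q_j$.
\item[$(c_j)$] $u_j\geq8\ell_j/10$ on the face $s_j=1$ of $Q_j$.
\end{itemize}
Property $(a_n)$ is trivial. Suppose that $Q_{j+1}$ has been defined and that $(a_j)$ holds.

\medskip
\emph{Step 1.} Choice of $b_j$ and proof of $(b_j)$.

Let $z_1,\dots,z_k$ be the images under $Q_{j+1}$ of the points whose coordinates are multiples of $\ell_0$. Then $k\leq N$. Since $(n+1)\delta\leq e\leq\ell_0/200$, \eqref{size} shows that every point of $Q_{j+1}$ lies within $\ell_0/40$ of some $z_i$. Put $w_1=z_1$, $w_i=\sigma_{w_{i-1}z_i}(1/i)$ and $w=w_k$. By \eqref{distconv},
\begin{equation}\label{jensen}
|w-a|\leq\frac1k\sum_i|z_i-a|+e\qquad\text{for all }a\in X.
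\end{equation}
In particular $|w-y|\leq1$. By the definition of $f_j^*$ we can choose $b_j$ with $u_j(w)\leq e$. Then
\[
|w-b_j|=f_j^*(w)+f_j(b_j)-u_j(w)\geq r(f_j)-e\geq11,
\]
so $|y-b_j|\geq10$, as required.

The function $\chi=\psi_j-\eta^ju_j$ equals $\psi_{j-1}+\eta^j(|\cdot-b_j|-f_j(b_j))$. Hence \eqref{jensen} gives $\chi(w)\leq\frac1k\sum_i\chi(z_i)+2e$. Using $(a_j)$ and \eqref{lower} we obtain
\[
\frac{\eta^j}{k}\sum_iu_j(z_i)\leq\frac1k\sum_i\psi_j(z_i)-\psi_j(w)+\eta^ju_j(w)+2e\leq9\eta^{j+1}.
\]
As $u_j\geq0$, each $u_j(z_i)$ is at most $9N\eta\leq\ell_0/20$. Therefore $u_j\leq\ell_0/10\leq\ell_j/10$ on $Q_{j+1}$.

\medskip
\emph{Step 2.} Moving towards $b_j$ hardly increases $\psi_{j-1}$.

Let $z\in Q_{j+1}$ and $z'=\sigma_{zb_j}(s\tau_j)$ with $s\in[0,1]$. We show that
\begin{equation}\label{flat}
\psi_{j-1}(z')\leq\psi_{j-1}(z)+3\eta^{j+1}.
\end{equation}
This is trivial for $j=0$. For $j\geq1$ we have $\psi_{j-1}=\eta^{j+1}f_j$. Since $-f_j(z)\leq f_j^*(z)$,
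\[
\psi_{j-1}(b_j)-\psi_{j-1}(z)\leq\eta^{j+1}\big(f_j(b_j)+f_j^*(z)\big)=\eta^{j+1}\big(|z-b_j|+u_j(z)\big).
\]
By \eqref{step} and $(b_j)$, $\tau_j(|z-b_j|+u_j(z))\leq1$. So convexity gives $\psi_{j-1}(z')\leq\psi_{j-1}(z)+\eta^{j+1}+2\delta$, which implies \eqref{flat}.

\medskip
\emph{Step 3.} Proof of $(c_j)$ and $(a_{j-1})$.

Let $z$ and $z'$ be as in Step 2. By $(a_j)$ and \eqref{lower}, $\psi_j(z')-\psi_j(z)\geq-6\eta^{j+1}$. Subtracting \eqref{flat} and dividing by $\eta^j$ we get $f_j^*(z')-f_j^*(z)\geq-9\eta$. If $s=1$, then \eqref{distconv} and \eqref{step} give $|z'-b_j|\leq|z-b_j|-0.9\,\ell_j+\delta$, and so
\[
u_j(z')\geq u_j(z)+0.9\,\ell_j-\delta-9\eta\geq0.8\,\ell_j .
\]
This is $(c_j)$. Now let $j\geq1$ and let $s$ be arbitrary. By \eqref{flat}, $(a_j)$ and the fact that $f_j^*$ is $1$-Lipschitz,
\[
\psi_{j-1}(z')-\psi_{j-1}(y)\leq3\eta^{j+1}+\big(\psi_j(z)-\psi_j(y)\big)+\eta^j|z-y|\leq6\eta^{j+1}+\eta^j\leq3\eta^j .
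\]
This is $(a_{j-1})$, and the claim is proved.

\medskip
Finally take $Q=Q_0$. The first assertion follows from \eqref{size}. By \eqref{step},
\[
|Q(s_0,\dots,s_n)-Q_j(s_j,\dots,s_n)|\leq2\sum_{i<j}\ell_i\leq\ell_j/40 .
\]
So $u_j\circ Q\leq0.15\,\ell_j$ on the face $s_j=0$, and $u_j\circ Q\geq0.75\,\ell_j$ on the face $s_j=1$. As $u_j$ is $2$-Lipschitz, the images of these faces are at distance at least $0.3\,\ell_j\geq\ell_0/4$.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{center}]
Let $R=\sup_{f\in\F}r(f_n)$.

Assume $(\mathrm{R}_n)$. If $R=\infty$, Proposition \ref{cube} applies with $\rho=k$ for every large integer $k$, and gives maps $Q^{(k)}$. Their ultralimit maps $[0,1]^{n+1}$ to the asymptotic cone of $X$ with scaling factors $1/k$ and base points $Q^{(k)}(0)$. It is Lipschitz, and the images of opposite faces are at distance at least $\ell_0/4$. By Lemma \ref{essential} the rank of $X$ is at least $n+1$, a contradiction. So $R<\infty$.

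Let $c(f)$ be any $\frac12$-minimizer of $f_n$, choosing $x$ when $f=|\cdot-x|$. For $g\in\Isom(X)$, the point $g\,c(f)$ is a $\frac12$-minimizer of $(f\circ g^{-1})_n$. Lemma \ref{radius} ii) and \eqref{defA} then give \eqref{centerineq} with $B=2R+1$.

Now assume $(\mathrm{D}_n)$. If $R>0$, Proposition \ref{cube} applies with $\delta=0$ and some small $\rho$. By Lemma \ref{essential}, the image of $Q$ is a compact subset of $X$ of dimension at least $n+1$, a contradiction. So $R=0$. By Lemma \ref{radius} ii), the closed set of $\epsilon$-minimizers of $f_n$ has diameter at most $2\epsilon$. Since $X$ is complete, $f_n$ has a unique minimum point $c(f)$. The same lemma with $\epsilon=0$ gives \eqref{centerineq} with $B=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $D>\D(\Sigma)$ and, with $\Sigma^0=\{\mathrm{id}\}$, define
\[
f(x)=\sup_{k\geq0}\ \sup_{g\in\Sigma^k}\big(|x-go|-kD\big).
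\]
This is finite because $|\Sigma^k|_o-kD$ is bounded above, and $f(x)\geq|x-o|$. So $f\in\F$. For $s\in\Sigma$ we have $f(s^{-1}x)\leq f(x)+D$, because $s\Sigma^k\subset\Sigma^{k+1}$. The same holds for $s^{-1}\in\Sigma$, so $\|f\circ s^{-1}-f\|\leq D$. By Theorem \ref{center}, $|\Sigma|_{c(f)}\leq AD+B$. Now let $D$ decrease to $\D(\Sigma)$.
\end{proof}

\section{Subgroups of discrete groups}\label{subgroups}

\subsection{Uniform speed of escape}

\begin{proof}[Proof of Corollary \ref{speed}]
Let $k$ be such that no point is moved at most $B+1$ by more than $k$ elements of $G$. A finite subgroup $H$ has $\D(H)=0$. So $d(H)\leq B$ by Theorem \ref{main}, and $\#H\leq k$.

If $\Sigma$ generates an infinite subgroup, then $\Pi=(\Sigma\cup\{1\})^k$ has at least $k+1$ elements, and hence $d(\Pi)\geq B+1$. Since $\D(\Pi)=k\D(\Sigma)$, Theorem \ref{main} gives $Ak\,\D(\Sigma)\geq1$. A second application yields
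\[
1+d(\Sigma)\leq A\,\D(\Sigma)+B+1\leq A\big(1+k(B+1)\big)\D(\Sigma).\qedhere
\]
\end{proof}

\subsection{Elements of large order}

In this subsection $X$ is $\delta$-convex and uniformly convex at large scale. For $x\neq z$ let
\[
S_a(x,z)=\frac{|a-z|-|a-x|}{|x-z|}
\]
be the mean slope, from $x$ to $z$, of the distance to $a$. Given $r,\theta>0$, we say that $y$ \emph{leads from $x$ to $z$} if
\[
|x-y|\leq(1+\theta)r,\qquad|x-z|\geq r,\qquad|y-z|\leq|x-z|-(1-\theta)r .
\]
We call a triple $(p,x,q)$ \emph{straight} if $|x-p|$ and $|x-q|$ are at most $(1+\theta/2)r$, and $|p-q|\geq(2-\theta/2)r$. The first half of the next proof is an argument of Karlsson and Margulis \cite{km}.

\begin{lema}\label{slopes}
For each $\epsilon>0$ there is $\theta\in(0,1)$ such that the following holds for all large $r$. If $(p,x,q)$ is straight, $p$ leads from $x$ to $x^-$, and $q$ leads from $x$ to $x^+$, then
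\[
S_a(x,x^+)\geq S_a(x^-,x)-4\epsilon\qquad\text{for all }a\in X.
\]
\end{lema}

\begin{proof}
Let $\alpha$ be the constant of uniform convexity for $\epsilon/4$, and let $\theta=\alpha/3$. Suppose that $y$ leads from $x$ to $z$. Put $y'=\sigma_{xz}(r/|x-z|)$ and $w=\sigma_{yy'}(1/2)$. By \eqref{distconv},
\[
|x-y'|\leq r+\delta,\qquad|w-z|\leq|x-z|-(1-\theta/2)r+2\delta .
\]
So for large $r$ both $y$ and $y'$ lie within $(1+\theta)r$ of $x$, while $|x-w|\geq(1-\theta)r>(1-\alpha)(1+\theta)r$. Uniform convexity gives $|y-y'|\leq\epsilon r/2$. Also $|a-y'|\leq|a-x|+rS_a(x,z)+\delta$ by \eqref{distconv}. Thus, for large $r$,
\begin{equation}\label{lead}
|a-y|-|a-x|\leq r\big(S_a(x,z)+\epsilon\big)\qquad\text{whenever $y$ leads from $x$ to $z$}.
\end{equation}

Since $(p,x,q)$ is straight, $x$ leads from $p$ to $q$ and from $q$ to $p$. Adding the two instances of \eqref{lead}, and using $S_a(p,q)=-S_a(q,p)$, we get $2|a-x|-|a-p|-|a-q|\leq2\epsilon r$. The hypotheses on $x^-$ and $x^+$ give
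\[
|a-p|+|a-q|-2|a-x|\leq r\big(S_a(x,x^-)+S_a(x,x^+)+2\epsilon\big).
\]
The lemma follows by adding these two inequalities.
\end{proof}

\begin{prop}\label{order}
Let $\Sigma\subset\Isom(X)$ be finite with $\D(\Sigma)>0$. For every $K\geq1$ there is a product $g$ of elements of $\Sigma$ such that $g^jo\neq o$ for $1\leq j\leq K$.
\end{prop}

\begin{proof}
For $\omega\in\Sigma^{\Z}$ define $h_i\in\Isom(X)$, $i\in\Z$, by $h_0=\mathrm{id}$ and $h_i=h_{i-1}\omega_i$, and put $x_i=h_io$. By the variational principle for continuous subadditive sequences \cite{sch}, $\D(\Sigma)$ is the supremum of $\lim_k\frac1k\int|x_0-x_k|\,d\mu$ over the ergodic shift-invariant probability measures $\mu$. Choose $\mu$ for which this limit $\lambda$ is positive, and let $e_k=\int|x_0-x_k|\,d\mu$. By Kingman's theorem, $|x_0-x_k|/k\to\lambda$ almost surely.

Let $\theta$ be given by Lemma \ref{slopes} for $\epsilon=1/(8K)$. Let $m$ be a large integer and $r=m\lambda$. For $k>m$ let $E_k$ be the event that
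\begin{itemize}
\item the triples $(x_{-m},x_0,x_m)$ and $(x_{k-m},x_k,x_{k+m})$ are straight, and
\item $x_m$ leads from $x_0$ to $x_k$, and $x_{k-m}$ leads from $x_k$ to $x_0$.
\end{itemize}
We claim that, for large $m$, the Ces\`aro means of $\mu(E_k)$ have lower limit greater than $1/2$.

Indeed, with probability tending to $1$ as $m\to\infty$, uniformly in $k$, both triples are straight and both $|x_0-x_m|$ and $|x_k-x_{k-m}|$ are at least $(1-\theta/2)r$. For fixed $m$, the probability that $|x_0-x_k|\geq r$ tends to $1$ as $k\to\infty$. Given these conditions, $E_k$ holds as soon as the non-negative quantities
\[
|x_0-x_m|+|x_m-x_k|-|x_0-x_k|\quad\text{and}\quad|x_0-x_{k-m}|+|x_{k-m}-x_k|-|x_0-x_k|
\]
are at most $\theta r/2$. Both have expectation $e_m+e_{k-m}-e_k$, whose Ces\`aro means in $k$ converge to $e_m-m\lambda=o(m)$. The claim follows from Markov's inequality. Fix such an $m$, large enough for Lemma \ref{slopes}.

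Let $W_i=(\omega_{i-m+1},\dots,\omega_{i+m})$, and let $\nu$ be its law on the finite set of words of length $2m$. Let $P$ be the set of pairs of words that occur as $(W_0,W_k)$ for some $k>m$ and some $\omega\in E_k$. By ergodicity, the laws of $(W_0,W_k)$ converge to $\nu\times\nu$ in the Ces\`aro sense. So $(\nu\times\nu)(P)>1/2$, and there are words $W,W'$ such that both $(W,W')$ and $(W',W)$ belong to $P$. Let $g_1$ and $g_2$ be the products $h_k$ that realize these two pairs, and put $g=g_1g_2$.

Let $v$ and $v'$ be the products of the left and right halves of $W'$. The triple $(v^{-1}o,o,v'o)$ is straight, $v^{-1}o$ leads from $o$ to $g_1^{-1}o$, and $v'o$ leads from $o$ to $g_2o$. The same holds for $W$, with $g_1$ and $g_2$ interchanged. Hence Lemma \ref{slopes} applies to any three consecutive terms of the sequence
\[
z_0=o,\quad z_1=g_1o,\quad z_2=go,\quad z_3=gg_1o,\quad z_4=g^2o,\quad\dots
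\]
Since $S_o(z_0,z_1)=1$, we get $S_o(z_i,z_{i+1})\geq1-4i\epsilon>0$ for $i<2K$. So $|o-z_i|$ is strictly increasing for $0\leq i\leq2K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torsion}]
By Corollary \ref{speed}, the finite subgroups of $G$ have order at most some $K$. So all elements of a torsion subgroup $H$ have order at most $K$. By Proposition \ref{order}, $\D(\Sigma)=0$ for every finite symmetric set $\Sigma\subset H$. By Corollary \ref{speed} again, each such $\Sigma$ generates a finite group, of order at most $K$. Therefore $\#H\leq K$.
\end{proof}

\section{Lipschitz maps}\label{maps}

\begin{proof}[Proof of Corollary \ref{lipschitz}]
For $p\in M$ define
\[
f^{(p)}(x)=\sup_{q\in Z}\big(|x-F(q)|-\lambda|p-q|\big).
\]
If $p\in Z$, then $|x-F(p)|\leq f^{(p)}(x)\leq|x-F(p)|+C$. For all $p,p'\in M$ we have $f^{(p)}\leq f^{(p')}+\lambda|p-p'|$. So every $f^{(p)}$ belongs to $\F$, and $\|f^{(p)}-f^{(p')}\|\leq\lambda|p-p'|$. Moreover $f^{(\gamma p)}=f^{(p)}\circ\gamma^{-1}$ for $\gamma\in\Gamma$. By Theorem \ref{center} with $B=0$, the map $\tilde F(p)=c(f^{(p)})$ has the required properties.
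\end{proof}

\section{Questions}\label{questions}

\subsection{Sets that are not symmetric}
Does \eqref{mainineq} hold for all bounded sets? Without symmetry, the function $f$ in the proof of Theorem \ref{main} satisfies only $f\circ s^{-1}\leq f+D$. The transform $f\mapsto f^*$ reverses inequalities, so this information does not survive \eqref{recursion}. Passing from $\Sigma$ to $\Sigma\cup\Sigma^{-1}$ can really change $\D$. If $P$ permutes the coordinates of $\R^n$ cyclically and $\Sigma$ consists of the maps $x\mapsto Px\pm e_1$, then $\D(\Sigma)=1/\sqrt n$ and $\D(\Sigma\cup\Sigma^{-1})=1$.

\subsection{Growth of the constant}
Formula \eqref{defA} gives $\log A(n)=O(n^4)$. Can $A(n)$ be taken polynomial in $n$?

\subsection{Torsion without uniform convexity}
Is Theorem \ref{torsion} true for every $\delta$-convex space of finite rank? Uniform convexity was used only in Lemma \ref{slopes}.

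\appendix

\section{Cubes with disjoint opposite faces}\label{appendix}

\begin{lema}\label{essential}
Let $Q$ be a Lipschitz map from $[0,1]^k$ to a metric space, and suppose that opposite faces have disjoint images. Then the image of $Q$ has covering dimension at least $k$, and $Q$ is bi-Lipschitz on a compact set of positive measure.
\end{lema}

\begin{proof}
Let $Y$ be the image, and let $Y_j^0$ and $Y_j^1$ be the images of the $j$-th pair of opposite faces. These sets are compact. If $\dim Y<k$, the theorem on partitions \cite[Thm. 1.7.9]{eng} gives closed sets $P_j\subset Y$ separating $Y_j^0$ from $Y_j^1$, with $\bigcap_jP_j=\emptyset$. Their preimages separate the opposite faces of the cube and have empty intersection. This is impossible \cite[Thm. 1.8.1]{eng}.

Let $\beta>0$ be the least of the distances between $Y_j^0$ and $Y_j^1$, and define the Lipschitz map $U:Y\to\R^k$ by $U_j(y)=\operatorname{dist}(y,Y_j^0)$. The function $U_j\circ Q$ vanishes on one face and is at least $\beta$ on the opposite one. By the Poincar\'e-Miranda theorem, $U(Y)$ contains $[0,\beta]^k$. So $Y$ has positive $k$-dimensional Hausdorff measure. By Kirchheim's area formula, the metric differential of $Q$ is a norm on a set of positive measure, and that set is a countable union of Borel sets on which $Q$ is bi-Lipschitz \cite{kir}. One of them contains a compact set of positive measure.
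\end{proof}

\end{document}
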